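\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{collapseagain}{Theorem~\ref{thm:collapse}}
\newtheorem*{joinagain}{Theorem~\ref{thm:join}}
\newtheorem*{vanishingagain}{Theorem~\ref{thm:vanishing}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Scal}{\mathcal{S}}
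\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\qfrak}{\mathfrak{q}}
\newcommand{\nul}{\mathrm{nul}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\TAQ}{TAQ}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Collapse of the Weiss tower of $BU(V)$ in Morava $E$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be the $K(h)$-local Bousfield--Kuhn functor. We prove that the Morava $E$-homology spectral sequence of $\Phi$ applied to the Weiss tower of $BU(V)$ collapses onto one line, for every $V$, every prime and every height. The same holds for the Goodwillie tower of an odd sphere. We determine the $E$-homology of $\Phi X$ for all spheres, unitary groups and symplectic groups~$X$.
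\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a height $h\geq 1$. Let $\Lcal_j$ be the complex of proper orthogonal decompositions of $\C^j$. Arone \cite{Arone} showed that the $j$th layer of the Weiss tower \cite{Weiss} of the functor $V\mapsto BU(V)$ is
\[
D_j=\Omega^\infty\bigl(\Map_*(\Lcal_j^\diamond,\Sigma^\infty S^{\mathrm{ad}_j})\wedge S^{V\otimes\C^j}\bigr)_{hU(j)}\qquad (j\geq 1),
\]
while $D_0=BU$. Bergner, Joachimi, Lesh, Stojanoska and Wickelgren \cite{BJLSW} studied the fixed points of $p$-toral groups on $\Lcal_j$. One of their aims was the conjecture of Arone and Lesh \cite[Section~12]{AL} that the homotopy spectral sequence of this tower collapses when $V=\C$. The model for that conjecture is the collapse for the Goodwillie tower of the circle, proved by Behrens \cite{Behrens-circle} and Kuhn \cite{Kuhn-Whitehead}. In both cases the homotopy groups being computed are known in advance. For larger unitary groups and spheres they are not, and one would like to know what the differentials leave behind. By Arone and Mahowald \cite{AM}, only finitely many layers matter at each chromatic height.

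In this paper we answer that question in Morava $E$-homology, for all $V$ and all heights. Let $\Phi$ be the $K(h)$-local Bousfield--Kuhn functor, so that $\pi_*\Phi X$ is the $K(h)$-local part of the unstable $v_h$-periodic homotopy of~$X$. Let $E$ be Morava $E$-theory of height~$h$, and put $R=\pi_0E$. The completed homology $E^\vee_*\Phi X$ is the input to the descent spectral sequence for $\pi_*\Phi X$.

The answer is expressed through the ring $\Gamma$ of additive power operations of~$E$. The $E$-cohomology of a space in degree zero is a $\Gamma$-module, and we write $\omega=\tilde E^0S^2$. We write $\nul$ for $R$ with all operations of positive weight acting by zero.

\begin{definition}
For a $\Gamma$-module $Q$ that is finitely generated and free over $R$, let $\Mcal_h(Q)=\Ext^h_\Gamma(Q,\nul)$.
\end{definition}

This $R$-module has an explicit finite presentation by functions on flags of subgroups of the formal group (Lemma~\ref{lem:truncation}). For $h=1$ it is the cokernel of the transpose of the Adams operation $\psi^p$.

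\begin{theorem}\label{thm:collapse}
Let $V$ have complex dimension $m$. The complex
\[
0\to E^\vee_2\Phi D_0\to E^\vee_1\Phi D_1\to E^\vee_0\Phi D_p\to\dots\to E^\vee_{1-h}\Phi D_{p^h}\to 0,
\]
given by the first differential in the Weiss tower of $BU(V)$, is exact except at $D_{p^{h-1}}$. Its homology there is $E^\vee_{2-h}\Phi BU(V)$, and
\[
E^\vee_t\Phi BU(V)\cong
\begin{cases}
\Mcal_h(E^0\CP^{m-1}) & t\equiv h \pmod 2,\\
0&\text{otherwise.}
\end{cases}
\]
The module $\Mcal_h(E^0\CP^{m-1})$ is nonzero if and only if $m\geq2$.
\end{theorem}

\begin{theorem}\label{thm:spheres}
\mbox{}
\begin{enumerate}
\item For $n\geq0$, the $E^\vee_*\Phi$-spectral sequence of the Goodwillie tower of $S^{2n+1}$ is concentrated, from the second page on, in the layer of degree~$p^h$. The module $E^\vee_t\Phi S^{2n+1}$ is $\Mcal_h(\omega^n)$ for $t\equiv h+1\pmod 2$, and is zero otherwise.
\item For $n\geq1$, the module $E^\vee_t\Phi S^{2n}$ is $\Mcal_h(\omega^{2n-1})$ for $t\equiv h+1\pmod 2$, and is $\Mcal_h(\omega^{n-1})$ otherwise.
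\end{enumerate}
\end{theorem}

Theorem~\ref{thm:resolved} gives the same kind of formula for a class of spaces that includes $Sp(m)$ and all complex and quaternionic Stiefel manifolds.

At height one, these calculations go back to Mahowald \cite{Mahowald} and Thompson \cite{Thompson} for spheres, and to Bousfield \cite{Bousfield} for $H$-spaces. At every height, Behrens and Rezk \cite{BR} identified the second page for $S^{2n+1}$ with $\Ext^*_\Gamma(\omega^n,\nul)$, and we rely on their work. At height two, Rezk \cite{Rezk-calc} showed that these groups are concentrated in one degree, and Zhu \cite{Zhu} gave presentations for them. Wang \cite{Wang} computed $\pi_*\Phi S^3$ at height two for $p\geq5$. For $h\geq3$ we know of no earlier determination of $E^\vee_*\Phi X$ for a simply connected sphere or a nonabelian compact connected Lie group.

Our theorems concern $E$-homology and not homotopy groups. They neither use nor imply the conjecture of \cite{AL}. They do show that no finite stage of the tower suffices once $\dim V\geq2$: no iterated loop space of $BU(V)$ splits off the corresponding loop space of a finite stage (Corollary~\ref{cor:nosplit}). They also show that the Cohen--Moore--Neisendorfer exponent is attained at every height (Corollary~\ref{cor:order}).

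We now outline the proof. The groups $\Ext^*_\Gamma(Q,\nul)$ are computed by a complex $B_{\leq h}(Q)$ of finite free $R$-modules in degrees $0,\dots,h$. It consists of cochains on the poset of finite subgroups of the $p$-divisible group $\G$ of~$E$. Away from the closed point of $\Spec R$, the group $\G$ acquires an \'etale quotient. We show that the poset then behaves like the join of the poset $\Scal^0$ of connected subgroups with a wedge of spheres. Call $Q$ \emph{admissible} if \'etale isogenies act invertibly on it (Definition~\ref{defn:admissible}), and put
\[
d(i,h)=(p^i-1)(p^{i+1}-1)\cdots(p^{h-1}-1),\qquad d(h,h)=1.
\]

\begin{joinagain}
Let $A$ be a complete noetherian local $R$-algebra over which the identity component of $\G$ has height $i$. For admissible $Q$, the complex $B_{\leq h}(Q)\otimes_RA$ is naturally quasi-isomorphic to the sum of $d(i,h)$ copies of the cochain complex $B(\Scal^0;N_Q)$ of connected subgroups, shifted up by $h-i$ degrees.
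\end{joinagain}

The locus where the identity component has height $i$ has codimension~$i$. The shift by $h-i$ is therefore exactly what the acyclicity lemma of Peskine and Szpiro requires.

\begin{vanishingagain}
If $Q$ is admissible, then $\Ext^s_\Gamma(Q,\nul)=0$ for $s\neq h$, and $\Mcal_h(Q)$ is annihilated by a power of~$p$.
\end{vanishingagain}

This settles spheres and finite Stiefel manifolds. The tower of $BU(V)$ involves the infinite unitary group, which we handle by induction on the height, using the join formula a second time.

Several ingredients are borrowed. Cochains on flags of subgroups come from Rezk \cite{Rezk-modular}; see also \cite{BR}. Splitting subgroups into connected and \'etale parts is a standard transchromatic method, as in \cite{SS}. Our poset arguments are Quillen's conical contractions \cite{Quillen}, carried out in families, and the join formula is analogous to the one for $\Lcal_j$ in \cite[Section~9]{BJLSW}. Senger and Sukarto \cite{SeSu} prove vanishing results for Tor groups over the ring of additive operations that arise from configuration spaces.

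The paper is arranged in two parts. The first is algebraic. Section~\ref{sec:complex} describes the isogeny complex, Section~\ref{sec:criterion} gives a cofinality criterion, and Section~\ref{sec:etale} treats \'etale subgroups. Section~\ref{sec:join} proves the join formula and the vanishing theorem. The second part is topological. Section~\ref{sec:spheres} treats spheres and Stiefel manifolds, and Section~\ref{sec:proof} proves Theorem~\ref{thm:collapse}.

\bigskip
\noindent{\bf Definitions, Notation, and Terminology}

We take $E$ to be the theory of the Honda formal group over $\F_{p^h}$. Thus $R=W(\F_{p^h})[[u_1,\dots,u_{h-1}]]$, with maximal ideal $\mfrak$. We set $u_0=p$ and $u_h=1$, and we write $R_i$ for the corresponding ring at height~$i$. For a spectrum $Y$, put $E^\vee_*Y=\pi_*L_{K(h)}(E\wedge Y)$.

We regard $\G$ as a $p$-divisible group over $\Spec R$, so that $\G_A$ is defined for every $R$-algebra~$A$. When $A$ is local, the map $R\to A$ is \emph{not} required to be local. A \emph{subgroup} is always a finite locally free closed subgroup scheme.

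The functor $\Phi$ takes pointed spaces to $K(h)$-local spectra. It preserves fiber sequences and filtered homotopy colimits, and $\Phi\Omega^\infty\simeq L_{K(h)}$; see \cite{Kuhn-guide}. For either calculus, $T_j$ denotes the $j$th stage of the tower and $D_j$ its $j$th layer.

\section{The isogeny complex}\label{sec:complex}

In this section we recall the description of $\Gamma$-modules by isogenies, and we write down a finite complex that computes $\Ext^*_\Gamma(Q,\nul)$.

The subgroups of $\G$ of order $p^j$ are classified by a finite free $R$-algebra $A_j$ \cite{Strickland-subgroups}. This holds over all $R$-algebras, and not only over complete local ones. Indeed, the functor of such subgroups is represented by a closed subscheme of a Grassmannian of quotients of $\Ocal(\G[p^j])$. Its closed fiber has one point, so it is finite over $R$, and hence it equals $\Spec A_j$.

The quotient of $\G$ by the universal subgroup is classified by a second map $t\colon R\to A_j$. It follows that chains $0=H_0\leq H_1\leq\dots\leq H_q$ with $|H_a/H_{a-1}|=p^{j_a}$ are classified by the finite free $R$-algebra
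\[
A_{j_1,\dots,j_q}=A_{j_1}\otimes_{t,R}A_{j_2}\otimes_{t,R}\dots\otimes_{t,R}A_{j_q}.
\]

The weight $j$ part of $\Gamma$ is $\Hom_R(A_j,R)$. A left $\Gamma$-module is an $R$-module $Q$ with $A_j$-linear maps $A_j\otimes_{t,R}Q\to A_j\otimes_RQ$ that are compatible with identities and composition of isogenies \cite{Strickland-symmetric,AHS,Rezk-congruence}. From now on, $Q$ is finitely generated and free over~$R$.

Let $A$ be a local $R$-algebra. A subgroup $H\subset\G_A$ determines a map $t_H\colon R\to A$, and we put
\[
N_Q(H)=\Hom_A(A\otimes_{t_H,R}Q,A).
\]
The $\Gamma$-module structure makes $N_Q$ a covariant functor on the poset of subgroups, compatible with base change.

\begin{definition}\label{defn:admissible}
The module $Q$ is \emph{admissible} if, over every local $R$-algebra, $N_Q(H)\to N_Q(H')$ is an isomorphism whenever $H'/H$ is \'etale.
\end{definition}

\begin{example}\label{ex:admissible}
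Isogenies act on $E^0\CP^\infty=R[[x]]$ by pulling back functions on the formal group \cite{AHS}. For $0\leq a\leq b$, let
\[
Q_{a,b}=(x^a)/(x^b).
\]
Then $Q_{0,m}=E^0\CP^{m-1}$ and $Q_{n,n+1}=\omega^n$. An isogeny with kernel $H$ induces a map on $\omega$ whose cokernel is the conormal module of the identity section of~$H$. This statement is preserved by base change, and the conormal module of an \'etale group is zero. So $\omega$ is admissible. Tensor products and extensions of admissible modules are admissible, and therefore so is every $Q_{a,b}$.
\end{example}

Define a cochain complex of $R$-modules by
\[
B^q(Q)=\prod_{j_1,\dots,j_q>0}N_Q(H_q),
\]
where $0=H_0<H_1<\dots<H_q$ is the universal chain over $A_{j_1,\dots,j_q}$. The differential is
\[
(\delta c)(H_1<\dots<H_{q+1})=\sum_{a=1}^{q+1}(-1)^a\,c(H_1<\dots<\widehat{H_a}<\dots<H_{q+1}),
\]
where the last term is pushed forward along $N_Q(H_q)\to N_Q(H_{q+1})$. This complex is $\Hom_\Gamma(-,\nul)$ applied to the normalized bar resolution of~$Q$, so its cohomology is $\Ext^*_\Gamma(Q,\nul)$.

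Let $B_{\leq j}(Q)$ be the quotient complex given by the chains with $|H_q|\leq p^j$. It consists of finite free modules in degrees $0,\dots,j$. We use the following consequence of Rezk's theorem that $\Gamma$ is Koszul of length $h$ \cite{Rezk-Koszul}, see also \cite{BR}: \emph{the weight $j$ part of the reduced bar complex of $\Gamma$ is acyclic for $j>h$.}

\begin{lemma}\label{lem:truncation}
For every $R$-algebra $A$, the map
\[
\lim_j\,\bigl(B_{\leq j}(Q)\otimes_RA\bigr)\longrightarrow B_{\leq h}(Q)\otimes_RA
\]
is a quasi-isomorphism. In particular, $B_{\leq h}(Q)$ computes $\Ext^*_\Gamma(Q,\nul)$. Thus $\Mcal_h(Q)$ is the module of sections of $N_Q(H_h)$ on the scheme of flags $H_1<\dots<H_h$ with $|H_a|=p^a$, modulo the sections that come from omitting one member of the flag.
\end{lemma}

\begin{proof}
The kernel of the surjection $B_{\leq j}(Q)\to B_{\leq j-1}(Q)$ is a sum of copies of the dual of the weight $j$ bar complex. For $j>h$ it is a bounded acyclic complex of free modules. It is therefore contractible, and remains so over~$A$.
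\end{proof}

\section{A cofinality criterion}\label{sec:criterion}

The schemes of subgroups need not be reduced, so we cannot argue with their geometric points alone. This section shows that a conical contraction can still be used if it commutes with base change.

Fix a complete noetherian local $R$-algebra $A$, for example a field. A \emph{test algebra} is a finite local $A$-algebra. Every finite $A$-algebra is a finite product of test algebras, and maps of test algebras are local.

\begin{definition}
A \emph{family of posets} is a functor $\Pcal$ from test algebras to posets with a least element $0$, such that base change preserves $0$ and strict inequalities. Put $\Pcal_+=\Pcal\setminus\{0\}$. A \emph{coefficient system} $N$ consists of a functor from each poset $\Pcal(A')$ to $A$-modules, together with compatible base change maps.
\end{definition}

A $q$-cochain is a rule that assigns an element of $N(x_q)$ to each test algebra $A'$ and each chain $x_0\leq\dots\leq x_q$ in $\Pcal(A')$, compatibly with base change. Cochains form a cosimplicial module, and hence a complex $C^*(\Pcal;N)$. The complex $C^*(\Pcal_+;N)$ is defined in the same way. Put
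\[
B(\Pcal;N)=\ker\bigl(C^*(\Pcal;N)\to C^*(\Pcal_+;N)\bigr).
\]
It consists of the cochains supported on chains with $x_0=0$. Since $0$ is the least element, $C^*(\Pcal;N)$ is a resolution of the value $N(0)$ over~$A$. Hence $B(\Pcal;N)$ is the homotopy fiber of $N(0)\to C^*(\Pcal_+;N)$.

Let $\Scal(A')$ be the poset of subgroups of $\G_{A'}$.

\begin{lemma}\label{lem:points}
The complex $B(\Scal;N_Q)$ is quasi-isomorphic to $B_{\leq h}(Q)\otimes_RA$, naturally in~$Q$.
\end{lemma}

\begin{proof}
A map from $A\otimes_RA_{j_1,\dots,j_q}$ to a test algebra factors through exactly one local factor. By the Yoneda lemma, a cochain is therefore the same as a choice of values on the universal chains. So the normalization of $B(\Scal;N_Q)$ is the limit in Lemma~\ref{lem:truncation}.
\end{proof}

\begin{proposition}\label{prop:cofinal}
Let $f\colon\Pcal\to\Qcal$ be a natural order-preserving map of families with $f^{-1}(0)=\{0\}$. For $y\in\Qcal_+(A')$, put
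\[
\Pcal_y=\{x\in\Pcal_+(A') : f(x)\leq y\}.
\]
Suppose given elements $x_y\in\Pcal_y$ and order-preserving maps $g_y\colon\Pcal_y\to\Pcal_y$, both compatible with base change, such that $x\leq g_y(x)\geq x_y$ for all $x\in\Pcal_y$. Then $B(\Qcal;N)$ and $B(\Pcal;f^*N)$ are quasi-isomorphic, naturally in~$N$.
\end{proposition}

\begin{proof}
Let $Z^{a,b}$ be the module of rules, compatible with base change, that assign an element of $N(y_b)$ to each pair of chains
\[
x_0\leq\dots\leq x_a\ \text{ in }\Pcal_+(A'),\qquad f(x_a)\leq y_0\leq\dots\leq y_b\ \text{ in }\Qcal_+(A').
\]
This is a first quadrant double complex.

Fix $a$. The poset of elements $y\geq f(x_a)$ has a least element. Inserting it at the start of a chain contracts the augmented complex $C^a(\Pcal_+;f^*N)\to Z^{a,*}$.

Now fix $b$. The inequalities $x\leq g_{y_0}(x)\geq x_{y_0}$ give a contraction of the augmented chain complex of $\Pcal_{y_0}$, by the usual prism formula. It commutes with base change, so it contracts the augmented complex $C^b(\Qcal_+;N)\to Z^{*,b}$.

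Thus $C^*(\Pcal_+;f^*N)$ and $C^*(\Qcal_+;N)$ both map quasi-isomorphically to the total complex of~$Z$. The two composites from $N(0)$ agree, and the result follows by taking homotopy fibers.
\end{proof}

\section{The poset of \'etale subgroups}\label{sec:etale}

We keep the ring $A$ of Section~\ref{sec:criterion}. Let $\G^0$ be the identity component of $\G_A$, let $i$ be its height, and put $r=h-i$. If $p$ is invertible in $A$, then $i=0$. Let $\Ecal\subset\Scal$ be the family of \'etale subgroups killed by~$p$, and let $\Ocal$ be the constant coefficient system with value $A'$ on $\Ecal(A')$. The goal of this section is the following calculation.

\begin{proposition}\label{prop:etale}
The complex $B(\Ecal;\Ocal)$ is homotopy equivalent to a free $A$-module of rank $d(i,h)$ placed in degree~$r$.
\end{proposition}

We begin with the discrete analogue, which is well known; compare \cite{Lusztig,Vogtmann}. For a subspace $U$ of $\F_p^n$, let $\Tcal(U)$ be the poset of nonzero subspaces $Y$ with $Y\cap U=0$.

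\begin{lemma}\label{lem:discrete}
If $\dim U=u$, then $\Tcal(U)$ is homotopy equivalent to a wedge of $d(u,n)$ spheres of dimension $n-u-1$.
\end{lemma}

\begin{proof}
We use downward induction on $u$. For $u=n$ the poset is empty, which is the $(-1)$-sphere. Otherwise choose $U'\supset U$ of dimension $u+1$. There are $p^u$ lines $\ell$ in $U'$ that do not lie in~$U$. For each of them, put
\[
\Tcal_\ell=\{Y\neq0 : Y\cap U'\subseteq\ell\}.
\]
These subposets are closed downward and cover $\Tcal(U)$. Any two of them meet in $\Tcal(U')$, and each is contracted by $Y\leq Y+\ell\geq\ell$. So $\Tcal(U)$ is equivalent to a wedge of $p^u-1$ unreduced suspensions of $\Tcal(U')$.
\end{proof}

The next lemma carries this over to group schemes with only one point. Let $\kappa$ be a field, and let $W$ be an $\F_p$-vector space of dimension~$r$. Let $F$ be a contravariant functor from finite $\F_p$-vector spaces, with all linear maps, to $\kappa$-vector spaces. Define a chain complex by
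\[
C_q(W;F)=\bigoplus_{0=Y_0<Y_1<\dots<Y_q\subseteq W}F(Y_q).
\]
Its differential is the alternating sum of the maps that omit $Y_1,\dots,Y_q$.

\begin{lemma}\label{lem:functor}
For every such $F$, the homology of $C_*(W;F)$ is concentrated in degree~$r$. If $\dim_\kappa F(Y)=p^{i\dim Y}$ for all $Y$, then it has dimension $d(i,i+r)$.
\end{lemma}

\begin{proof}
First let $F=\kappa[\Hom(-,U)]$. Taking graphs identifies pairs $(Y,\phi\colon Y\to U)$, where $0\neq Y\subseteq W$, with the elements of the poset $\Tcal(U)$ formed in $W\oplus U$. So $C_*(W;F)$ is the augmented chain complex of $\Tcal(U)$, shifted up by one. By Lemma~\ref{lem:discrete}, its homology lies in degree~$r$.

An arbitrary $F$ has a resolution $\dots\to F_1\to F_0\to F$ by direct sums of these representable functors. Since $C_*(W;-)$ is exact, the total complex of $C_*(W;F_\bullet)$ computes the homology of $C_*(W;F)$. That homology therefore vanishes below degree~$r$. There are no chains above degree~$r$.

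The dimension in degree $r$ is now determined by the Euler characteristic. Under the stated hypothesis, this is the same as for the functor $\kappa[\Hom(-,\F_p^i)]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:etale}]
Over a test algebra, one can decide on the closed fiber whether a subgroup is \'etale and killed by~$p$. Hence chains in $\Ecal$ are classified by unions of components of the schemes $\Spec(A\otimes_RA_{j_1,\dots,j_q})$. The normalization of $B(\Ecal;\Ocal)$ is thus a bounded complex of finite free $A$-modules. Its formation commutes with passage to an algebraic closure $\kappa$ of the residue field. Such a complex is homotopy equivalent to a minimal one, whose ranks are the dimensions of its cohomology over~$\kappa$. So we may assume that $A=\kappa$.

Now $\G_\kappa[p]=\G^0[p]\times W$, where $W$ is a constant $\F_p$-vector space of dimension~$r$. Over a test algebra, an element of $\Ecal$ is a constant group that projects injectively to~$W$. It is therefore the graph of a homomorphism $Y\to\G^0[p]$, for some subspace $Y\subseteq W$. A chain in $\Ecal$ is a chain of subspaces together with such a homomorphism on the largest one.

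It follows that the normalization of $B(\Ecal;\Ocal)$ is dual to $C_*(W;F)$, where $F(Y)$ is the linear dual of the coordinate ring of the finite scheme $\underline{\Hom}(Y,\G^0[p])$. This is contravariant for all linear maps, and it has dimension $p^{i\dim Y}$. Lemma~\ref{lem:functor} finishes the proof.
\end{proof}

\section{Joins and vanishing}\label{sec:join}

We now separate the connected subgroups from the \'etale ones. Let $\Scal^0\subset\Scal$ be the family of connected subgroups, that is, of subgroups of~$\G^0$.

\begin{theorem}\label{thm:join}
Let $A$ be a complete noetherian local $R$-algebra over which $\G^0$ has height~$i$. For admissible $Q$, the complex $B_{\leq h}(Q)\otimes_RA$ is quasi-isomorphic to the sum of $d(i,h)$ copies of $B(\Scal^0;N_Q)$, shifted up by $h-i$ degrees. The quasi-isomorphism is natural in~$Q$.
\end{theorem}

\begin{proof}
Let $K$ be a connected subgroup and $J$ an \'etale subgroup, over a test algebra. Their intersection is connected and unramified, so it is trivial. Hence $K\oplus J$ is a subgroup, and we have a map of families
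\[
f\colon\Scal^0\times\Ecal\to\Scal,\qquad f(K,J)=K\oplus J.
\]

We check the hypothesis of Proposition~\ref{prop:cofinal}. Let $H\neq0$ be a subgroup. Test algebras are complete local rings, so the identity component $H^0$ is a subgroup and its formation commutes with base change. If $H^0\neq0$, we use the contraction
\[
(K,J)\leq(H^0,J)\geq(H^0,0).
\]
If $H^0=0$, then $H$ is \'etale, and $(0,H[p])$ is the greatest element of the fiber over~$H$. Base change preserves each of the two cases. By Lemma~\ref{lem:points} and Proposition~\ref{prop:cofinal},
\[
B_{\leq h}(Q)\otimes_RA\simeq B(\Scal^0\times\Ecal;f^*N_Q).
\]

Since $Q$ is admissible, $N_Q(K)\to N_Q(K\oplus J)$ is an isomorphism. So $f^*N_Q$ is pulled back from the first factor. A chain starting at $(0,0)$ is a pair of chains starting at $0$, and the algebra that classifies such pairs is the tensor product of the two classifying algebras. The one for $\Ecal$ is finite free over $A$ in each cosimplicial degree. The Eilenberg--Zilber theorem now gives
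\[
B(\Scal^0\times\Ecal;f^*N_Q)\simeq B(\Scal^0;N_Q)\otimes_AB(\Ecal;\Ocal).
\]
The theorem follows from Proposition~\ref{prop:etale}.
\end{proof}

We need a special case of the acyclicity lemma \cite[Lemme~1.8]{PS}. Let $0\to L_e\to\dots\to L_0\to0$ be a complex of finite free modules over a noetherian local ring of depth at least~$e$. If $H_s(L)$ has finite length for all $s>0$, then $H_s(L)=0$ for all $s>0$.

\begin{theorem}\label{thm:vanishing}
If $Q$ is admissible, then $\Ext^s_\Gamma(Q,\nul)=0$ for $s\neq h$, and $\Mcal_h(Q)$ is annihilated by a power of~$p$.
\end{theorem}

\begin{proof}
Write $L=B_{\leq h}(Q)$. Let $\qfrak$ be a prime of $R$, and let $i$ be the least index with $u_i\notin\qfrak$. Over the residue field $\kappa(\qfrak)$, the group $\G^0$ has height~$i$. By Theorem~\ref{thm:join}, the complex $L\otimes\kappa(\qfrak)$ has no cohomology below degree $h-i$. So the minimal model of $L_\qfrak$ is a complex of finite free modules in degrees $h-i,\dots,h$. On the other hand, $\qfrak$ contains the regular sequence $u_0,\dots,u_{i-1}$, so $R_\qfrak$ has depth at least~$i$.

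Suppose that $\bigoplus_{s<h}H^s(L)$ is nonzero, and take $\qfrak$ minimal in its support. The modules $H^s(L_\qfrak)$ with $s<h$ then have finite length. By the acyclicity lemma they vanish, which is a contradiction.

Finally, $d(0,h)=0$. So $L_\qfrak$ is acyclic whenever $p\notin\qfrak$, and the finitely generated module $\Mcal_h(Q)$ is killed by a power of~$p$.
\end{proof}

Thus $B_{\leq h}(Q)$ is a free resolution of $\Mcal_h(Q)$, and $\Mcal_h$ is exact on admissible modules. With this in hand, the join formula compares different heights. We use the name $Q_{a,b}$ for the modules of Example~\ref{ex:admissible} at every height.

\begin{proposition}\label{prop:heights}
Let $A$ be a complete noetherian local $R$-algebra with algebraically closed residue field of characteristic~$p$. Let $\G^0$ have height $i$, and choose a local map $R_i\to A$ that classifies it. Then
\[
\Tor^R_s\bigl(\Mcal_h(Q_{a,b}),A\bigr)\cong\Tor^{R_i}_s\bigl(\Mcal_i(Q_{a,b}),A\bigr)^{\oplus d(i,h)}
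\]
for all $s$, compatibly with the maps $Q_{a,b+1}\to Q_{a,b}$.
\end{proposition}

\begin{proof}
The classifying map exists by Lubin--Tate theory, since $\G^0$ is a one-dimensional formal group. The family $\Scal^0$ is then the family of all subgroups for the theory of height~$i$.

We claim that the two coefficient systems agree as well. Given $e$, we have $[p^n](x)\in(p^e,x^b)$ for large~$n$. So modulo $p^e$, the module $Q_{a,b}$ equals $I^a/I^b$, where $I$ is the augmentation ideal of $\G[p^n]$. This description commutes with every base change, is functorial in isogenies, and depends only on the identity component. Test algebras are $p$-complete, so the claim follows.

By Lemma~\ref{lem:points} at height $i$, the complex $B(\Scal^0;N_{Q_{a,b}})$ is the base change to $A$ of the height $i$ complex $B_{\leq i}(Q_{a,b})$, up to natural quasi-isomorphism. Now take cohomology in Theorem~\ref{thm:join}, using Theorem~\ref{thm:vanishing} at heights $h$ and~$i$.
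\end{proof}

Let $R_{(p)}$ denote the discrete valuation ring obtained by localizing $R$ at the prime ideal~$pR$.

\begin{corollary}\label{cor:generic}
There is an isomorphism
\[
\Mcal_h(Q_{a,b})\otimes_RR_{(p)}\cong\bigl(\Mcal_1(Q_{a,b})\otimes_{\Z_p}R_{(p)}\bigr)^{\oplus d(1,h)}.
\]
In particular, over $R_{(p)}$ the module $\Mcal_h(\omega^n)$ becomes free of rank $d(1,h)$ over $R_{(p)}/p^n$, and $\Mcal_h(E^0\CP^{m-1})$ has length $d(1,h)\binom m2$.
\end{corollary}

\begin{proof}
Let $\kappa$ be an algebraic closure of the fraction field of $R/p$. Lifting the images of the $u_j$ is done by means of the Frobenius lift $u_j\mapsto u_j^p$ on $R$, which gives a map $R\to W(R)\to W(\kappa)$. Then $R_{(p)}\to W(\kappa)$ is an extension of discrete valuation rings with uniformizer~$p$, so it preserves elementary divisors. Apply Proposition~\ref{prop:heights} with $A=W(\kappa)$ and $s=0$.

At height one, $B_{\leq1}(Q)$ is the transpose of $\psi^p\colon Q\to Q$, up to sign. Since $\psi^p$ acts on $\omega^n$ by $p^n$, the last assertions follow.
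\end{proof}

For $h=2$ and $n=1$, this agrees with Zhu's formula $\Mcal_2(\omega)\cong(R/p)^{p-1}$ \cite{Zhu}.

\section{Spheres and Stiefel manifolds}\label{sec:spheres}

In this section we turn the vanishing theorem into statements about towers. We index the relevant layers by writing $D_{(k)}=D_{p^k}$ for $k\geq0$ and $D_{(-1)}=D_0$.

\begin{definition}
A Goodwillie or Weiss tower under a space $X$ is \emph{even} if the following conditions hold.
\begin{enumerate}
\item The map $\Phi X\to\Phi T_{p^h}$ is an equivalence.
\item All layers other than $D_{(-1)},\dots,D_{(h)}$ are annihilated by~$\Phi$.
\item The module $E^\vee_*\Phi D_{(k)}$ is concentrated in degrees congruent to $1-k$ modulo~$2$.
\end{enumerate}
In this case, $\Lambda^*(X)$ denotes the complex with $\Lambda^k(X)=E^\vee_{1-k}\Phi D_{(k)}$, whose differential is given by the connecting maps.
\end{definition}

The complex $\Lambda^*(X)$, extended periodically, is the first page of a finite spectral sequence that converges to $E^\vee_*\Phi X$. Taylor towers preserve fiber sequences of functors. So if $X'\to X\to X''$ comes from such a fiber sequence and the towers of $X'$ and $X''$ are even, then the tower of $X$ is even, and
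\begin{equation}\label{eq:ses}
0\to\Lambda^*(X')\to\Lambda^*(X)\to\Lambda^*(X'')\to0
\end{equation}
is exact for reasons of parity.

We now state the results that we quote. For a finite pointed complex $X$, let $\TAQ(E^X)$ be the topological Andr\'e--Quillen cohomology of the augmented commutative $E$-algebra $E^{X_+}$, with coefficients in~$E$. Let $Q(X)$ be the module of indecomposables of $E^*X$ in degree~$1$. It is naturally a $\Gamma$-module, in such a way that $Q(\Sigma Y)=\tilde E^0Y$ \cite{Rezk-Koszul,Rezk-calc}. Thus $Q(S^{2n+1})=\omega^n$.

\begin{proposition}[\cite{AM,BR}; see also \cite{BR-survey,Rezk-calc}]\label{prop:BR}
\mbox{}
\begin{enumerate}
\item The Goodwillie tower of $S^{2n+1}$ is even. The modules $\Lambda^k(S^{2n+1})$ are finite free, and they form the Koszul complex that computes $\Ext^*_\Gamma(\omega^n,\nul)$.
\item There is a natural map $L_{K(h)}(E\wedge\Phi X)\to\TAQ(E^X)$, and it is an equivalence when $X$ is an odd sphere.
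\item If $E^*X$ is an exterior algebra on finitely many odd classes, then there is a natural spectral sequence abutting to $\pi_{t-s}\TAQ(E^X)$. Its second page in bidegree $(s,t)$ is $\Ext^s_\Gamma(Q(X),\nul)$ for $t$ odd, and zero for $t$ even.
\end{enumerate}
\end{proposition}

The spectral sequence in (3) is the Bousfield--Kan spectral sequence given by the bar resolution of $E^{X_+}$ by free algebras. In particular, it converges completely if its second page lies on one line.

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Part (1) follows from Proposition~\ref{prop:BR}(1) and Theorem~\ref{thm:vanishing}. Since every class comes from the last layer, we also find that
\begin{equation}\label{eq:zero}
E^\vee_*\Phi S^{2n+1}\to E^\vee_*\Phi T_jS^{2n+1}\quad\text{is zero for } j<p^h.
\end{equation}

For $p$ odd, part (2) follows from the $p$-local splitting $\Omega S^{2n}\simeq S^{2n-1}\times\Omega S^{4n-1}$. For $p=2$, the EHP sequence $S^{2n-1}\to\Omega S^{2n}\to\Omega S^{4n-1}$ maps to a fiber sequence
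\[
T_{2^h}S^{2n-1}\to\Omega T_{2^h}S^{2n}\to\Omega T_{2^{h-1}}S^{4n-1}
\]
by \cite[Corollary~2.1.4]{Behrens-EHP}. After applying $\Phi$, the connecting map $\Omega^2S^{4n-1}\to S^{2n-1}$ therefore factors through $\Omega^2T_{2^{h-1}}S^{4n-1}$. By \eqref{eq:zero} it is zero in $E$-homology. So at every prime we have short exact sequences
\[
0\to E^\vee_{t-1}\Phi S^{2n-1}\to E^\vee_t\Phi S^{2n}\to E^\vee_t\Phi S^{4n-1}\to0.
\]
For each $t$, one of the two outer terms is zero.
\end{proof}

\begin{corollary}\label{cor:order}
Let $n\geq1$. At every prime and height, $p^{n-1}$ does not annihilate $E^\vee_*\Phi S^{2n+1}$. If $p$ is odd, the identity map of $\Phi S^{2n+1}$ has order exactly~$p^n$.
\end{corollary}

\begin{proof}
The first statement follows from Corollary~\ref{cor:generic}. For odd $p$, the $p^n$th power map on $\Omega^{2n}(S^{2n+1}\langle2n+1\rangle)$ is $p$-locally null \cite{CMN,Neisendorfer}. Applying $\Phi$ gives the upper bound.
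\end{proof}

We pass to spaces built from odd spheres.

\begin{theorem}\label{thm:resolved}
Suppose given finite pointed complexes $*=X_0,X_1,\dots,X_m=X$ and fiber sequences $X_{j-1}\to X_j\to S^{2n_j+1}$ such that each $E^*X_j\to E^*X_{j-1}$ is onto. Then $E^\vee_t\Phi X$ is naturally isomorphic to $\Mcal_h(Q(X))$ for $t\equiv h+1\pmod2$, and is zero otherwise. The module $\Mcal_h(Q(X))$ has a filtration with quotients $\Mcal_h(\omega^{n_j})$.
\end{theorem}

\begin{proof}
By induction and the Leray--Hirsch theorem, $E^*X_j$ is free over $E^*S^{2n_j+1}$ and is exterior on $j$ odd classes. The squares of these classes vanish because $E^*X_j$ is torsion-free. Hence there are short exact sequences of $\Gamma$-modules
\[
0\to\omega^{n_j}\to Q(X_j)\to Q(X_{j-1})\to0,
\]
and $Q(X)$ is admissible.

Freeness also shows that $E^{S^{2n_j+1}_+}\to E^{(X_j)_+}\to E^{(X_{j-1})_+}$ is a cofiber sequence of augmented commutative $E$-algebras. The functor $\TAQ$ takes it to a fiber sequence. By induction, the map of Proposition~\ref{prop:BR}(2) is an equivalence for~$X$. By Theorem~\ref{thm:vanishing}, the spectral sequence of Proposition~\ref{prop:BR}(3) lies on the line $s=h$. The last statement holds because $\Mcal_h$ is exact.
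\end{proof}

The theorem applies to $U(m)$, $SU(m)$, $Sp(m)$, and all complex and quaternionic Stiefel manifolds. Restriction along $\Sigma(\CP^{m-1}_+)\to U(m)$ identifies $Q(U(m))$ with $Q_{0,m}$. So, compatibly with the inclusions $U(m)\subset U(m+1)$,
\begin{equation}\label{eq:Um}
E^\vee_{1-h}\Phi U(m)\cong\Mcal_h(Q_{0,m})\quad\text{and}\quad E^\vee_{-h}\Phi U(m)=0.
\end{equation}

To bring in the Weiss tower, consider the functor
\[
X_m(V)=U(V\oplus\C^m)/U(V).
\]
It is the fiber of $BU(V)\to BU(V\oplus\C^m)$, and $X_m(0)=U(m)$.

\begin{proposition}\label{prop:stiefel}
The Weiss tower of $X_m(V)$ is even, and $\Lambda^*(X_m(V))$ is a resolution of $E^\vee_{1-h}\Phi X_m(V)$ by finite free modules in degrees $0,\dots,h$. The map $\Lambda^*(X_{m-1}(V))\to\Lambda^*(X_m(V))$ is split injective in each degree.
\end{proposition}

\begin{proof}
There is a natural fiber sequence $X_{m-1}(V)\to X_m(V)\to S(V\oplus\C^m)$. The base is an odd sphere, and its Weiss tower is its Goodwillie tower; see \cite[Section~1.5]{Kuhn-Whitehead}. The result follows by induction from \eqref{eq:ses} and Theorem~\ref{thm:spheres}(1).
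\end{proof}

\section{Proof of the collapse theorem}\label{sec:proof}

It remains to let $m$ tend to infinity. A colimit of free resolutions is a resolution, but completing it can create new homology. We control this through the module
\[
\Mcal_h^\infty=\colim_m\Mcal_h(Q_{0,m}).
\]

\begin{proposition}\label{prop:infinite}
If $h\geq2$, then $u_1$ acts bijectively on $\Mcal_h^\infty$. Consequently $\Tor^R_*(\Mcal_h^\infty,R/\mfrak)=0$.
\end{proposition}

\begin{proof}
We assume the result at the heights $i$ with $2\leq i<h$. Let $L$ be the two-term complex $u_1\colon\Mcal_h^\infty\to\Mcal_h^\infty$.

We first show that $L\otimes^{\mathbb L}_R\kappa(\qfrak)$ is acyclic for every prime $\qfrak\neq\mfrak$. If $p\notin\qfrak$, this holds because $\Mcal_h^\infty$ is $p$-power torsion. If $u_1\notin\qfrak$, it is clear. In the remaining case, $\G^0$ has height $i$ over $\kappa(\qfrak)$, with $2\leq i<h$. Let $\kappa$ be an algebraic closure of $\kappa(\qfrak)$. Passing to the colimit in Proposition~\ref{prop:heights} gives
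\[
\Tor^R_*(\Mcal_h^\infty,\kappa)\cong\Tor^{R_i}_*(\Mcal_i^\infty,\kappa)^{\oplus d(i,h)}.
\]
The map $R_i\to\kappa$ factors through the residue field of $R_i$, so the right side vanishes by the inductive hypothesis.

A complex over a noetherian ring is acyclic if its derived tensor product with every residue field is acyclic \cite[Lemma~2.12]{Neeman}. Hence $L_\qfrak$ is acyclic for all $\qfrak\neq\mfrak$. In other words, every homology class of $L$ is killed by a power of~$\mfrak$.

Now let $Y$ be the colimit, in $E$-modules, of the spectra $L_{K(h)}(E\wedge\Phi U(m))$. By \eqref{eq:Um}, the homotopy groups of $Y/u_1$ are the two homology groups of $L$, repeated periodically. On the other hand, $U=\Omega^\infty\Sigma ku$, so
\[
L_{K(h)}Y\simeq L_{K(h)}(E\wedge\Phi U)\simeq L_{K(h)}(E\wedge\Sigma ku).
\]
This is contractible because $h\geq2$. So $Y/u_1$ is $K(h)$-acyclic, which means that its iterated cofiber by $u_0,\dots,u_{h-1}$ is zero.

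Suppose that a nonzero $E$-module has $\mfrak$-power torsion homotopy. Then no $u_j\in\mfrak$ acts injectively on its homotopy, so its cofiber by $u_j$ is again nonzero with $\mfrak$-power torsion homotopy. Its iterated cofiber is therefore nonzero. We conclude that $Y/u_1\simeq0$, so $L$ is acyclic. The second statement follows because $u_1$ acts on the Tor groups both bijectively and by zero.
\end{proof}

\begin{proposition}\label{prop:zero}
The Weiss tower of $BU(V)$ is even for every $V$. For $V=0$, the complex $\Lambda^*(BU(V))$ is exact.
\end{proposition}

\begin{proof}
The fiber of $BU(V)\to T_0=BU$ is the homotopy colimit of the $X_m(V)$. Both $T_j$ and $\Phi$ commute with this colimit. By Proposition~\ref{prop:stiefel}, the fiber has an even tower, and
\[
\Lambda^k(BU(V))=\Bigl(\colim_m\Lambda^k(X_m(V))\Bigr)^{\wedge}_{\mfrak}\qquad(k\geq0).
\]
Here we use that the colimit is a free module, so that $K(h)$-localization has the effect of completing it. The remaining layer is $\Phi BU=L_{K(h)}\Sigma^2ku$. It is contractible for $h\geq2$, and it has even $E$-homology for $h=1$. So the tower of $BU(V)$ is even.

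Now let $V=0$. If $h=1$, the spectral sequence has three adjacent columns, and by parity only the first differential can be nonzero. It converges to $E^\vee_*\Phi(*)=0$, so the complex is exact.

If $h\geq2$, then $\Lambda^{-1}=0$. By Proposition~\ref{prop:stiefel} and \eqref{eq:Um}, the complex $\colim_m\Lambda^*(U(m))$ is a free resolution of $\Mcal_h^\infty$. By Proposition~\ref{prop:infinite} it is exact modulo~$\mfrak$, and hence modulo every power of~$\mfrak$. Its completion is the limit of a tower of surjections of exact complexes, so it is exact.
\end{proof}

We can now assemble the main result.

\begin{collapseagain}
If $\dim V=m$, then the cohomology of $\Lambda^*(BU(V))$ is concentrated in degree $h-1$, where it is
\[
E^\vee_{2-h}\Phi BU(V)\cong\Mcal_h(E^0\CP^{m-1}).
\]
This module is nonzero if and only if $m\geq2$, and $E^\vee_{1-h}\Phi BU(V)=0$.
\end{collapseagain}

\begin{proof}
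The construction of the Weiss tower commutes with the shift $V\mapsto V\oplus\C^m$. So the fiber sequence $X_m(-)\to BU(-)\to BU(-\oplus\C^m)$, evaluated at $0$, gives a short exact sequence
\[
0\to\Lambda^*(U(m))\to\Lambda^*(BU(0))\to\Lambda^*(BU(\C^m))\to0.
\]
The middle complex is exact by Proposition~\ref{prop:zero}. Hence
\[
H^k\Lambda^*(BU(\C^m))\cong H^{k+1}\Lambda^*(U(m)).
\]
By Proposition~\ref{prop:stiefel} and \eqref{eq:Um}, the right side is $\Mcal_h(Q_{0,m})$ for $k=h-1$ and is zero otherwise. The spectral sequence therefore collapses, and this determines $E^\vee_*\Phi BU(V)$. The module is nonzero for $m\geq2$ by Corollary~\ref{cor:generic}. It is zero for $m\leq1$ because $\Phi$ annihilates a point and $\CP^\infty$.
\end{proof}

\begin{corollary}\label{cor:nosplit}
Let $X$ be $BU(V)$ with $\dim V\geq2$ and with its Weiss tower, or $S^{2n+1}$ with $n\geq1$ and with its Goodwillie tower. For no $a$ and $j$ does the map $\Omega^aX\to\Omega^aT_j$ have a left homotopy inverse, even after localization at~$p$.
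\end{corollary}

\begin{proof}
Choose $h$ with $p^{h-1}>j$. By Theorems~\ref{thm:collapse} and~\ref{thm:spheres}, the map $E^\vee_*\Phi X\to E^\vee_*\Phi T_j$ is zero. By Corollary~\ref{cor:generic}, its source is not.
\end{proof}

\end{document}
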